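\documentclass[11pt,letterpaper]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\drop}{drop}
\DeclareMathOperator{\hub}{hub}
\DeclareMathOperator{\tip}{tip}
\DeclareMathOperator{\exc}{exc}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\mst}{\mathrm{mst}}
\newcommand{\E}{\mathbb{E}}

\title{Covers and Adaptive Witnesses:\\ Steiner Tree Bounds below $\ln(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two upper bounds for the Steiner tree problem have long stood at $\ln(4)\approx1.386$: the approximation ratio, due to Byrka, Grandoni, Rothvo\ss\ and Sanit\`a, and the integrality gap of the hypergraphic relaxation, due to Goemans, Olver, Rothvo\ss\ and Zenklusen. We improve both, for general graphs and arbitrary edge costs.

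Our main result is a deterministic $1.315$-approximation. We first separate distance scales and reduce the problem, at an arbitrarily small loss, to covering terminals by rooted trees of bounded size. In this covering problem a sampled tree may attach to any terminal that is already covered. We exploit this freedom through two upper bounds on the cost of the tree, one submodular and one linear, and show that they cannot both be large.

We also prove that the integrality gap of the hypergraphic relaxation is at most $\ln(4)-\frac1{720}<1.385$. The proof is a rounding algorithm that postpones some of the random choices defining a witness tree.
\end{abstract}

\section{Introduction}

The Steiner tree problem asks for a cheapest tree connecting a given set of terminals in a graph. A minimum spanning tree on the terminals is a $2$-approximation, and a ratio below $\frac{96}{95}$ is $\mathbf{NP}$-hard to achieve~\cite{CC}. Greedy methods led to the $1.55$-approximation of Robins and Zelikovsky~\cite{RZ}. In 2010, Byrka, Grandoni, Rothvo\ss\ and Sanit\`a~\cite{BGRS} reached $\ln(4)+\epsilon$ by iteratively rounding a hypergraphic relaxation. Goemans, Olver, Rothvo\ss\ and Zenklusen~\cite{GORZ} then proved that the integrality gap of this relaxation is at most $\ln(4)$, and Traub and Zenklusen~\cite{TZ} obtained both results by local search. The best lower bound on the gap that we know of is $8/7$~\cite{KPT}.

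Later progress has concerned special graphs or other relaxations. Hyatt-Denesik, Jabal Ameli and Sanit\`a~\cite{HJS} proved a bound of $\frac{991}{732}\approx1.354$ for Steiner-claw-free graphs. Byrka, Grandoni and Traub~\cite{BGT} showed that the weaker bidirected cut relaxation has a gap below $2$, and Paschmanns and Traub~\cite{PT} lowered this to $1.898$. To our knowledge, neither $\ln(4)$ bound has been improved for general graphs; see the account in~\cite{PT}.

The three proofs of $\ln(4)$ share one device. Each component receives a \emph{witness tree} on its terminals, which is fixed once and for all, and an edge is paid for until all of its witnesses are gone. Fixed witness trees cannot give a bound below $\frac{991}{732}$, even on Steiner-claw-free graphs~\cite{HJS}. We depart from them in two ways.

First, we show that Steiner tree is, up to a factor $1+\epsilon$, a weighted set cover problem with sets of bounded size. When the natural covering LP is rounded, every covered terminal is already connected to a common root. The part of a sampled tree that we buy can therefore be chosen afresh each time. This gives a $1.315$-approximation. The running time is polynomial but, as with the earlier algorithms, far from practical.

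Second, we let witness trees react to deletions. This gives a bound of $\ln(4)-\frac1{720}$ on the integrality gap of the hypergraphic relaxation, and so improves the main theorem of~\cite{GORZ}. We do not know whether the ratio $1.315$ also holds against this relaxation.

Several ingredients come from earlier work. Cutting a tree at randomly shifted levels is in the spirit of Borchers and Du~\cite{BD}. Using one bound early in a sampling process and another late is reminiscent of the analysis of loss contraction~\cite{RZ,CKP}. Our bound on the integrality gap builds on the random witness trees and the bridge lemma of~\cite{BGRS}, the harmonic potential of~\cite{GORZ}, and the exchange step of~\cite{TZ}.

\section{Discussion of results and techniques}

\subsection{The component-based LP and the main results}

Let $G=(V,E)$ be a connected graph with terminals $R\subseteq V$ and costs $c:E\to\mathbb{Q}_+$. We write $\OPT$ for the cost of an optimal Steiner tree. We write $\mst\le2\,\OPT$ for the cost of a minimum spanning tree on $R$ under shortest-path distances. Let $z^+=\max\{z,0\}$ and $z^-=(-z)^+$, and let $[\cdot]$ denote an indicator.

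A \emph{component} is a tree in $G$ whose terminals are exactly its leaves, of which there are at least two. We identify it with its terminal set when convenient. The hypergraphic relaxation, in the form used in~\cite{GORZ}, minimizes $\cost(x)=\sum_Qx_Q\,c(Q)$ over vectors $x\ge0$ indexed by components, subject to
\begin{equation}\tag{\textsc{lp}}\label{lp}
\sum_Qx_Q(|S\cap Q|-1)^+\le|S|-1\quad(\emptyset\ne S\subseteq R),\qquad \sum_Qx_Q(|Q|-1)=|R|-1 .
\end{equation}

\begin{theorem}\label{thm:apx}
There is a deterministic polynomial-time algorithm that returns a Steiner tree of cost at most $1.315\cdot\OPT$.
\end{theorem}

\begin{theorem}\label{thm:gap}
Let $\alpha=\ln(4)-\frac1{720}<1.385$. There is a randomized algorithm that, given $\epsilon>0$ and a feasible solution $x$ of~\eqref{lp}, returns a Steiner tree of expected cost at most $(\alpha+\epsilon)\cost(x)$, in time polynomial in the input size and $1/\epsilon$. In particular, the integrality gap of~\eqref{lp} is at most $\alpha$.
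\end{theorem}

\subsection{From Steiner trees to covers}

A \emph{rooted instance} has a distinguished terminal $r$ and a set $A$ of other terminals. For $Q\subseteq A$, let $T_Q$ be a cheapest tree connecting $Q\cup\{r\}$. For a constant $k$, consider the following LP, with one variable for each nonempty $Q\subseteq A$ of size at most $k$:
\begin{equation}\tag{$\textsc{cov}_k$}\label{cov}
\min\Big\{\sum_Qx_Q\,c(T_Q)\ :\ \sum_{Q\ni a}x_Q=1\ \ \forall a\in A,\quad x\ge0\Big\}.
\end{equation}
It can be solved in polynomial time, since each $T_Q$ can be computed by the algorithm of Dreyfus and Wagner~\cite{DW}. The LP has no connectivity constraints, and its value may be far above the optimum of the rooted instance. Nevertheless, rounding it is enough.

\begin{theorem}\label{thm:red}
Let $\gamma\ge1$. Suppose that for every fixed $k$ one can find in polynomial time, for any rooted instance, a Steiner tree of cost at most $\gamma$ times the value of~\eqref{cov}. Then for every fixed $m\in\mathbb N$ there is a $\gamma(1+18/m)$-approximation for the Steiner tree problem.
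\end{theorem}

To see why, suppose that all relevant distances lie within a constant factor of some $\theta$. Add a root at distance $\theta$ from every terminal, and cut an optimal tree into large pieces of bounded size. One root edge per piece adds little to the cost. Conversely, each root edge in a solution pays for a spanning tree edge that can replace it. A general instance is first split into bands of scales to which this argument applies. The proof is in Appendix~\ref{app:red}.

\subsection{The algorithm}

Let $x$ be feasible for~\eqref{cov}. For $S\subseteq Q$, let $f_Q(S)$ be the least cost of a subgraph of $T_Q$ that joins every terminal of $S$ to some vertex of $(Q\setminus S)\cup\{r\}$.

Let each set $Q$ arrive according to an independent Poisson process of rate $x_Q$. Let $U_t$ be the set of terminals that lie in no set that has arrived by time $t$; we call them \emph{uncovered}. When $Q$ arrives, with $S$ its set of uncovered terminals, we buy a subgraph attaining $f_Q(S)$. By induction, all covered terminals are connected to $r$. The heart of the paper is the following bound, proved in Section~\ref{sec:deep}.

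\begin{proposition}\label{prop:key}
For every $Q$, we have $\int_0^\infty\E f_Q(Q\cap U_t)\,dt\le1.3145\cdot c(T_Q)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:apx}]
We derandomize the process. For $S\subseteq Q$, let $\Phi_Q(S)=\int_0^\infty\E f_Q(S\cap U_t)\,dt$. Conditioning on the first arrival gives
\[ \sum_Px_P\big(\Phi_Q(S)-\Phi_Q(S\setminus P)\big)=f_Q(S). \]
Together with $\Phi_Q(\emptyset)=0$, this lets us compute all values of $\Phi_Q$ in order of increasing $|S|$. Put $\Phi(U)=\sum_Qx_Q\Phi_Q(Q\cap U)$. Then
\[ \sum_Px_P\big(\Phi(U)-\Phi(U\setminus P)-f_P(P\cap U)\big)=0 . \]
Sets $P$ disjoint from $U$ contribute nothing. So if $U\neq\emptyset$, some $P$ meeting $U$ has $f_P(P\cap U)\le\Phi(U)-\Phi(U\setminus P)$.

Start with $U=A$. Repeatedly choose such a $P$, buy the corresponding subgraph, and remove $P$ from $U$. The total cost is at most $\Phi(A)\le1.3145\sum_Qx_Qc(T_Q)$. Now apply Theorem~\ref{thm:red} with $m=50000$.
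\end{proof}

\subsection{The integrality gap}

The reduction of Theorem~\ref{thm:red} cuts an \emph{integral} tree into large pieces. We do not know how to regroup a fractional solution of~\eqref{lp} with small components in the same way. Theorem~\ref{thm:gap} therefore needs a separate argument, and its gain is much smaller.

In the witness tree of~\cite{BGRS}, each Steiner node picks one of its two children at random. Once a witness edge below one child has been deleted, it typically pays to pick the other child. The obstacle is that one contraction may delete witness edges below both children, which cancels the gain. We leave the random choices open in small \emph{gadgets}. A contraction that is harmful for one outcome of these choices then turns out to be helpful for another. The proof is in Appendix~\ref{app:gap}.

\section{Deeper into the cost of a sampled tree}\label{sec:deep}

In this section we prove Proposition~\ref{prop:key}. Fix $Q$ and write $T=T_Q$ and $f=f_Q$. Each terminal is covered at rate $1$, so it lies in $U_t$ with probability $p=e^{-t}$. Put $q=1-p$. These events are correlated, but the correlation is harmless for submodular functions.

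\begin{lemma}\label{lem:corr}
Let $F:2^Q\to\mathbb R$ be submodular, and let $S$ contain each element of $Q$ independently with probability $p$. Then $\E F(Q\cap U_t)\le\E F(S)$.
\end{lemma}
\begin{proof}
Let $g$ be submodular on the subsets of $P$, and let $P'$ contain each element of $P$ independently with probability $\pi$. Then $\E g(P')\ge(1-\pi)g(\emptyset)+\pi g(P)$; see~\cite{FMV}.

By time $t$, each set $P$ has arrived independently with probability $\pi_P=1-e^{-tx_P}$. Condition on all other arrivals, let $S'$ be the subset of $Q$ that they leave uncovered, and take $g(Y)=F(S'\setminus Y)$. The inequality shows that the expectation does not decrease if the elements of $P$ arrive independently, each with probability $\pi_P$. After this has been done for every $P$, each $a\in Q$ is uncovered independently with probability $\prod_{P\ni a}e^{-tx_P}=p$.
\end{proof}

\subsubsection*{Notation}

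Add edges of cost zero, prune, and suppress nodes of degree two, so that the leaves of $T$ are exactly $Q\cup\{r\}$ and all other nodes have degree three. Root $T$ at $r$, and call the neighbor of $r$ the \emph{top node}. From now on, ``node'' and ``leaf'' exclude $r$. For a node $v$, let $T_v$ be the subtree below $v$, and define:
\begin{itemize}
\item $c_v$, the cost of the \emph{stem} of $v$, that is, the edge to its parent;
\item $h_v$, the distance from $v$ to a nearest leaf of $T_v$;
\item $\ell_v=c_v+h_v$ and $g_v=(h_v-c_v)^+$.
\end{itemize}
When discussing an internal node $v$, we call its children $1$ and $2$, in such a way that $h_v=\ell_1\le\ell_2$. Let $\hub(v)=\hub(1)$, where a leaf is its own hub. Thus $\hub(v)$ is at distance $h_v$ from $v$. Put $j_v=\min\{c_v,h_v,g_1+g_2\}$ for internal nodes and $j_v=0$ for leaves. Finally, let
\[ C=\sum_vc_v,\quad \Lambda=\sum_v(c_v-h_v)^+,\quad I=\sum_v\min\{c_v,h_v\},\quad \Gamma=\sum_vg_v,\quad J=\sum_vj_v . \]
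Then $C=c(T)=\Lambda+I$ and $\sum_vh_v=\Gamma+I$.

\subsubsection*{A submodular bound}

In our first bound, an uncovered terminal climbs towards the root. It may stop at any node whose hub is covered, and connect to that hub.

\begin{lemma}\label{lem:sub}
$\E f(Q\cap U_t)\le pC+pqI+q^2\min\{p\Gamma,J\}$.
\end{lemma}
\begin{proof}
For a set $X$ of nodes, let
\[ \psi(X)=\sum_{v\in X}c_v+\sum_{v\text{ internal}}h_v\,[\,v\notin X\text{ and some child of $v$ is in }X\,]. \]
Let $\hat f(S)$ be the minimum of $\psi(X)$ over all $X\supseteq\{v:\hub(v)\in S\}$.

We have $f\le\hat f$. Indeed, buy the stems of $X$, and for each $v$ counted in the second sum buy the path to $\hub(v)$, which is not in $S$.

The indicator in $\psi$ equals $[X\cap\{v,1,2\}\ne\emptyset]-[v\in X]$, so $\psi$ is submodular. If $X$ and $X'$ are allowed for $S$ and $S'$, then $X\cup X'$ is allowed for $S\cup S'$ and $X\cap X'$ for $S\cap S'$. Hence $\hat f$ is submodular. By Lemma~\ref{lem:corr}, it suffices to bound $\E\hat f(S)$ when $S$ contains each leaf independently with probability $p$.

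We evaluate $\hat f(S)$ by dynamic programming. Consider the least contribution of the nodes of $T_v$ to $\psi$, not counting $c_v$. Call it $A_v$ if $v\in X$ and $B_v$ if $v\notin X$. For a leaf, $A_v=0$. For an internal node, $A_v=\sum_{w=1,2}\min\{A_w+c_w,B_w\}$. If $\hub(v)\in S$, then $B_v=\infty$. Otherwise $B_v=0$ for a leaf, and $B_v=\min\{B_1+B_2,A_v+h_v\}$ for an internal node. With $N_v=B_v-A_v$, this gives
\[ \hat f(S)=\sum_v\min\{c_v,N_v\},\qquad N_v=\min\{h_v,(N_1-c_1)^++(N_2-c_2)^+\}, \]
where the second formula holds for internal $v$ with $\hub(v)\notin S$.

Let $\tilde N_v\le h_v$ be the value of $N_v$ for the set $S\setminus\{\hub(v)\}$. Put $u_v=\E\min\{c_v,\tilde N_v\}$ and $Y_v=(\tilde N_v-c_v)^+\le g_v$. Since $\tilde N_v$ is independent of the event $\hub(v)\in S$,
\[ \E\hat f(S)=pC+q\sum_vu_v . \]
For a leaf, $u_v=Y_v=0$. For an internal node, $\tilde N_v=h_v$ if $\hub(2)\in S$, and otherwise $\tilde N_v=\min\{h_v,Y_1+Y_2\}$. Moreover, $(Y_1,Y_2)$ is independent of the event $\hub(2)\in S$. It follows that
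\[ u_v\le p\min\{c_v,h_v\}+qj_v,\qquad u_v+\E Y_v=\E\tilde N_v\le ph_v+q(\E Y_1+\E Y_2),\qquad \E Y_v\ge pg_v . \]
Summing the first inequality gives $\sum_vu_v\le pI+qJ$. Summing the second and using the third gives
\[ \sum_vu_v\le p\sum_vh_v-p\sum_v\E Y_v\le p(\Gamma+I)-p^2\Gamma=pI+pq\Gamma.\qedhere \]
\end{proof}

\subsubsection*{A linear bound}

The first bound is weak when costs grow quickly towards the root. In that case, however, an expensive stem is needed only if everything below it is uncovered, so its cost can be spread over many terminals.

We define \emph{credits} $M_v\ge0$ from the top down, starting with credit $0$ at the top node. At an internal node $v$, put $M=M_v+c_v$ and distinguish three cases:
\begin{center}
\begin{tabular}{clccc}
case & condition & $M_1$ & $M_2$ & $z_v$\\\hline
(a) & $M\le\ell_2$ & $M$ & $\ell_1$ & $\ell_1$\\
(b) & $\ell_2<M\le\ell_1+\ell_2$ & $\ell_2$ & $\ell_1$ & $\ell_1+\ell_2-M$\\
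(c) & $M>\ell_1+\ell_2$ & $\ell_2+\xi_1$ & $\ell_1+\xi_2$ & $0$
\end{tabular}
\end{center}
In case (c), we split $\xi=M-\ell_1-\ell_2$ into $\xi_1,\xi_2\ge0$ so that
\[ \min\{\xi_1,g_1\}+\min\{\xi_2,g_2\}=\min\{\xi,g_1+g_2\}. \]
For a leaf $a$, put $z_a=0$ and $y_a=M_a+c_a$. Let $Z=\sum_vz_v$. In every case $M_1+M_2=M_v+c_v+z_v$, and so $y(Q)=C+Z$.

\begin{lemma}\label{lem:lin}
For all $S\subseteq Q$ we have $f(S)\le y(S)$. Hence $\E f(Q\cap U_t)\le p(C+Z)$.
\end{lemma}
\begin{proof}
Call a leaf \emph{open} if it is in $S$. An internal node is open if child $1$ is open in case (a), and if both children are open in cases (b) and (c). Let $S_v$ be the part of $S$ in $T_v$. We buy edges of $T_v$ from the bottom up and maintain the following.
\begin{itemize}
\item If $v$ is open, every terminal of $S_v$ is joined to $v$ or to a leaf outside $S$, at total cost at most $y(S_v)-M_v-c_v$.
\item If $v$ is not open, every terminal of $S_v$ is joined to a leaf outside $S$, at total cost at most $y(S_v)$. Moreover, $v$ can be joined to such a leaf at extra cost at most $h_v$.
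\end{itemize}
This is clear for leaves. At an internal node $v$, buy the stem of each open child $w$, which leaves a surplus of $M_w$.

If $v$ is open, the total surplus is at least $M_v+c_v$, by the table. If neither child is open, $v$ can be joined through child $1$ at cost at most $\ell_1=h_v$. Otherwise $v$ is not open, one child $w$ is open, and the other child $w'$ is not; in case (a) this forces $w=2$. The table gives $M_w\ge\ell_{w'}$, which pays for joining $v$ to a leaf outside $S$ through $w'$.

Finally, if the top node is open, we buy its stem.
\end{proof}

\subsubsection*{The two bounds cannot both be large}

\begin{lemma}\label{lem:trade}
We have \textup{(i)} $Z\le\Lambda$, and \textup{(ii)} $Z+\Gamma+J\le2\Lambda$.
\end{lemma}
\begin{proof}
Both parts are inductions from the leaves upwards. At an internal node $v$ we keep the notation $M=M_v+c_v$.

(i) Let $\sigma_v$ be the sum of $(c_u-h_u)^+-z_u$ over the nodes $u$ of $T_v$. We claim that
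\[ \sigma_v\ge\min\{\ell_v,(\ell_v+M_v)/2\}. \]
At the top node this gives $\Lambda-Z\ge0$. For a leaf, $\sigma_v=\ell_v$. For an internal node, $(\ell_v+M_v)/2=(\ell_1+M)/2$, and $\sigma_2\ge(\ell_1+\ell_2)/2$ because $M_2\ge\ell_1$. In cases (b) and (c) we also have $\sigma_1\ge\ell_1$. The three cases give
\begin{align*}
\text{(a)}\quad\sigma_v&\ge\min\{\ell_1,\tfrac12(\ell_1+M)\}+\tfrac12(\ell_1+\ell_2)-\ell_1=\tfrac12\big(\min\{\ell_1,M\}+\ell_2\big)\ge\tfrac12(\ell_1+M),\\
\text{(b)}\quad\sigma_v&\ge\ell_1+\tfrac12(\ell_1+\ell_2)-(\ell_1+\ell_2-M)=\tfrac12(\ell_1+M)+\tfrac12(M-\ell_2)\ge\tfrac12(\ell_1+M),\\
\text{(c)}\quad\sigma_v&\ge2h_v+(c_v-h_v)^+\ge\ell_v .
\end{align*}

(ii) Put $\delta_v=\ell_2-\ell_1$ for internal nodes and $\delta_v=0$ for leaves. Let $\tau_v$ be the sum of $(c_u-h_u)^++\delta_u-z_u-j_u$ over the nodes $u$ of $T_v$. We claim that
\[ \tau_v\ge\min\{M_v,\ell_v+g_v\}. \]
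For a leaf, $\tau_v=\ell_v$ and $g_v=0$. For an internal node, $\tau_2\ge\ell_1$ in all cases, and $\tau_1\ge\ell_1$ in case (b). In case (c), $\tau_w\ge\ell_1+\min\{\xi_w,g_w\}$ for $w=1,2$. Using $j_v\le c_v$, we get
\begin{align*}
\text{(a)}\quad\tau_v&\ge\min\{M,\ell_1\}+\ell_2-\ell_1-j_v\ge M-c_v=M_v,\\
\text{(b)}\quad\tau_v&\ge\ell_1+\ell_2-(\ell_1+\ell_2-M)-j_v\ge M_v,\\
\text{(c)}\quad\tau_v&\ge\ell_1+\ell_2+\min\{\xi,g_1+g_2\}+(c_v-h_v)^+-j_v .
\end{align*}
In case (c), if $\xi\le g_1+g_2$, the right side is at least $M-j_v\ge M_v$. Otherwise we use $j_v\le g_1+g_2$, and the right side is at least $2h_v+(c_v-h_v)^+=\ell_v+g_v$. This proves the claim.

At the top node the claim gives $Z+J\le\Lambda+\sum_v\delta_v$. Now sum $\ell_1+\ell_2=2h_v+\delta_v$ over the internal nodes. The left side is at most $\sum_v\ell_v=C+\sum_vh_v$. Hence $\sum_v\delta_v\le C-\sum_vh_v=\Lambda-\Gamma$, and (ii) follows.
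\end{proof}

\subsubsection*{Proof of Proposition~\ref{prop:key}}

Substitute $p=e^{-t}$, so that $|dt|=dp/p$. Use Lemma~\ref{lem:lin} for $p\le0.207$ and Lemma~\ref{lem:sub} for larger $p$. In the latter, take the term $p\Gamma$ up to $p=0.437$ and the term $J$ beyond. The integral is then at most
\[ C+0.207\,Z+I\int_{0.207}^1q\,dp+\Gamma\int_{0.207}^{0.437}q^2\,dp+J\int_{0.437}^1\frac{q^2}p\,dp . \]
The three integrals are
\[ \frac{0.793^2}2<0.3145,\qquad\frac{0.793^3-0.563^3}3<0.107,\qquad\ln\frac1{0.437}-1.126+\frac{1-0.437^2}2<0.107 . \]
By Lemma~\ref{lem:trade}, the total is at most
\[ C+0.1\,Z+0.107\,(Z+\Gamma+J)+0.3145\,I\le C+0.314\,\Lambda+0.3145\,I\le1.3145\,C.\tag*{$\square$} \]

\appendix

\section{Separating the scales}\label{app:red}

Here we prove Theorem~\ref{thm:red}. Contract all edges of cost zero, and assume $|R|\ge2$. Put $\kappa=m2^m$ and $k=2\kappa$. The algorithm tries every shift $s\in\{0,\dots,m-1\}$ and keeps the best result.

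For $j\in\mathbb Z$, let $\theta_j=2^{s+jm}$. The \emph{$j$-clusters} are the connected components of the graph on $R$ that joins terminals at distance at most $\theta_j$. Let $n_j$ be their number. Exactly $n_j-1$ edges of a minimum spanning tree on $R$ are longer than $\theta_j$, so
\begin{equation}\label{eq:nj}
\sum_j\theta_j(n_j-1)\le2\,\mst .
\end{equation}
Let $G_j$ be obtained from $G$ by contracting each $j$-cluster to a single terminal. Let $j_1$ be the largest index with $\theta_{j_1}\le\mst/m$. Let $j_0\le j_1$ be the largest index at most $j_1$ for which all clusters are singletons. The difference $j_1-j_0$ is polynomial in the input size.

\paragraph{The algorithm.}
For each $j_0\le j<j_1$, add to $G_j$ a root joined to every terminal by an edge of cost $\theta_{j+1}$. Let $L_j$ be the value of~\eqref{cov} on this rooted instance, and find a Steiner tree of cost at most $\gamma L_j$.

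Delete the root. If it had degree $d$, we save $d\theta_{j+1}$ and are left with $d$ trees. Adding at most $d-1$ paths of length at most $\theta_{j+1}$ makes every $(j+1)$-cluster connected in $G_j$. The cost for this $j$ is thus still at most $\gamma L_j$.

Finally, $G_{j_1}$ has $n_{j_1}\le1+\mst/\theta_{j_1}\le1+\kappa$ terminals, so we can compute an optimal Steiner tree in it. Let $L_{j_1}$ be its cost. By induction on $j$, the union of everything bought connects $R$. It remains to prove the following.

\begin{lemma}
For some shift $s$, we have $\sum_{j=j_0}^{j_1}L_j\le(1+18/m)\,\OPT$.
\end{lemma}
\begin{proof}
View each edge as a segment whose length is its cost. The \emph{height} of a point is its distance to $R$. Let $T^*$ be an optimal Steiner tree, and let $N(\tau)$ be the number of its points of height $\tau$. Along each edge the height is piecewise linear with slopes $\pm1$, so $\int_0^\infty N(\tau)\,d\tau=\OPT$.

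As $s$ and $j$ vary, the intervals $[\theta_j/4,\theta_j/2]$ tile $(0,\infty)$. Hence for some $s$, the integral of $N$ over the intervals belonging to $s$ is at most $\OPT/m$. Choose $\tau_j\in[\theta_j/4,\theta_j/2]$ minimizing $N_j=N(\tau_j)$. Then
\begin{equation}\label{eq:Nj}
\sum_j\theta_jN_j\le4\,\OPT/m .
\end{equation}

Let $F_j$ consist of the part of $T^*$ with height in $[\tau_j,\tau_{j+1}]$, together with a shortest path to $R$ from each point of $T^*$ of height $\tau_j$. For $j=j_1$, use the interval $[\tau_j,\infty)$ instead. The total length of $F_{j_0},\dots,F_{j_1}$ is at most $\OPT+\sum_j\tau_jN_j$.

Distinct $j$-clusters are more than $2\tau_j$ apart, so their closed $\tau_j$-neighborhoods are disjoint. A path in $T^*$ of height at most $\tau_j$ therefore stays in one such neighborhood. If each of its ends is a terminal or has height $\tau_j$, then in $G_j$ the path can be replaced by a detour within $F_j$ through the contracted cluster.

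It follows that $F_{j_1}$ connects all terminals of $G_{j_1}$, and so its length is at least $L_{j_1}$. For $j<j_1$, it follows that $F_j$ joins every terminal of $G_j$ to a point of $T^*$ of height $\tau_{j+1}$. If there is no such point, then $F_j$ connects all the terminals. In either case, at most $N_{j+1}+1$ connected components of $F_j$ contain terminals of $G_j$.

Take a spanning tree of each such component, and use edges of length zero to make it binary with the terminals at leaves. Repeatedly cut off a minimal subtree with at least $\kappa$ terminals. This partitions the terminals of $G_j$ into at most $N_{j+1}+1+n_j/\kappa$ groups. Each group has at most $2\kappa$ terminals, and the groups are connected by edge-disjoint subtrees. Adding one root edge per group gives a solution of~\eqref{cov}. Since $\theta_{j+1}/\kappa=\theta_j/m$,
\[ L_j\le\text{length}(F_j)+\theta_{j+1}N_{j+1}+2\theta_{j+1}+\theta_j(n_j-1)/m . \]
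We have $\sum_{j<j_1}2\theta_{j+1}\le4\theta_{j_1}\le4\,\mst/m$. Together with \eqref{eq:nj}, \eqref{eq:Nj} and $\tau_j\le\theta_j/2$, this gives
\[ \sum_jL_j\le\OPT+\tfrac32\sum_j\theta_jN_j+6\,\mst/m\le(1+18/m)\,\OPT.\qedhere \]
\end{proof}

\section{Adaptive witness trees and the integrality gap}\label{app:gap}

Here we prove Theorem~\ref{thm:gap}. Let $H(n)=1+\frac12+\dots+\frac1n$, with $H(0)=0$.

Let $W$ be a spanning tree on a set $N$, and let $\emptyset\ne L\subseteq N$. We write $\mathcal B_W(L)$ for the family of sets $B\subseteq W$ such that each connected component of $W-B$ contains exactly one element of $L$. Every such $B$ has $|L|-1$ edges, all in the subtree spanning $L$. For weights $\omega$ on $W$, let $\drop_\omega(L)=\max\{\omega(B):B\in\mathcal B_W(L)\}$. We need the bridge lemma of~\cite{BGRS} for weights of either sign.

\begin{lemma}\label{lem:bridge}
If $x\ge 0$ satisfies the constraints of~\eqref{lp} on the terminal set $N$, then $\sum_Lx_L\drop_\omega(L)\ge\omega(W)$ for every $\omega:W\to\mathbb R$.
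\end{lemma}
\begin{proof}
By the equality constraint, adding a constant to $\omega$ changes both sides equally. So assume $\omega>0$. For $\theta\ge0$, let $\mathcal P$ be the partition of $N$ formed by the edges of weight at most $\theta$, and let $n(L)$ be the number of parts meeting $L$.

The best $B$ is the complement of a minimum spanning tree of $W/L$, so it has $n(L)-1$ edges heavier than $\theta$. Subtracting the constraints for the parts of $\mathcal P$ from the equality constraint gives $\sum_Lx_L(n(L)-1)\ge|\mathcal P|-1$. The right side is the number of edges of $W$ heavier than $\theta$. Now integrate over $\theta$.
\end{proof}

\subsubsection*{Links, gadgets and the potential}

We \emph{decorate} a copy of a component as follows. Make it binary as in Section~\ref{sec:deep}, rooted at any of its terminals. Each internal node has a fair coin that selects a \emph{preferred} child. Let $\tip(v)$ be the leaf reached from $v$ by following preferred children.

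The \emph{link} of an internal node is the path between the tips of its children. The \emph{root link} is the path from the root to the tip of the top node. Viewed as edges between terminals, the links form a spanning tree on the terminals of the component. This is the witness tree of~\cite{BGRS}.

We toss only some of the coins. The top node gets type $0$, $1$ or $2$ with probabilities $\frac12,\frac14,\frac14$. The other nodes get their types from the top down:
\begin{itemize}
\item A node of type $0$ tosses its coin. Its preferred child gets type $0$, and the other child gets type $1$.
\item The children of a node of type $1$ get type $2$.
\item The children of a node of type $2$ get type $0$.
\end{itemize}
A top node of type $2$ also tosses its coin. The distribution $(\frac12,\frac14,\frac14)$ is stationary, so every node has type $1$ with probability $\frac14$.

Each internal node $v$ of type $1$, with children $w_1$ and $w_2$, forms a \emph{gadget}. The coins of $v,w_1,w_2$ are left untossed, and we call their values an \emph{outcome} of the gadget. The gadget owns up to four links:
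\begin{itemize}
\item the link $t$ of the parent of $v$, or the root link if $v$ is the top node;
\item the link $f$ of $v$;
\item the link $f_i$ of $w_i$, for each $w_i$ that is internal.
\end{itemize}
One end of $t$ is $\tip(v)$, and the other is a fixed terminal $o$. In every outcome, these links form a spanning tree on the same set $N$ of at most five terminals. The outcome affects no other link, and no link belongs to two gadgets. Links in no gadget are \emph{plain}. The edges from $w_1$ and $w_2$ to their children are the \emph{bottom edges}, and the \emph{bonus} $b$ of the gadget is $\frac1{180}$ times their total cost.

To \emph{dissolve} a gadget is to fix its coins and make its links plain. A \emph{configuration} is a collection of decorated copies in which some gadgets may have been dissolved and some plain links deleted. We require that the remaining links form a spanning tree on $R$ in every outcome. Let $n_e$ be the number of remaining links through an edge $e$ of a copy. The edges with $n_e\ge1$ connect $R$, and the \emph{cost} of the configuration is their expected total cost. Its \emph{potential} is
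\[ \Psi=\E\sum_ec(e)H(n_e)-\sum_{\text{gadgets}}b\ \ge0, \]
where the expectation is over the untossed coins. Give each link the \emph{share} $\Delta=\sum_ec(e)/n_e$, summed over its edges. The expected shares add up to the cost of the configuration.

\begin{lemma}\label{lem:new}
A freshly decorated copy of a component $Q$ contributes at most $\alpha\,c(Q)$ to $\Psi$ in expectation.
\end{lemma}
\begin{proof}
Taken together, all coins are fair and independent. We have $n_e>i$ only if the $i$ nodes met on the way up from the lower end of $e$, starting with that end, are all preferred children. Hence $\E H(n_e)\le\sum_{i\ge0}2^{-i}/(i+1)=\ln(4)$. If $e$ is not incident to the top node, it is a bottom edge with probability $\frac14$, which subtracts $c(e)/720$. If $e$ is incident to the top node, then $\E H(n_e)\le\frac54<\alpha$.
\end{proof}

\subsubsection*{Deletions inside a gadget}

Fix a gadget and an outcome. Let $w_s$ be the preferred child of $v$ and $w_{\bar s}$ the other child. Let $P_i$ be the path from $v$ to $\tip(w_i)$. The link $f$ is $P_1\cup P_2$, the link $t$ contains $P_s$, and $f_i$ contains all of $P_i$ except its first edge.

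For $e\in P_1\cup P_2$, let $m_e$ be the number of links other than $t$ through $e$. Then $m_e=1$ on the first edge of $P_i$, $m_e=2$ on the second, and $m_e\ge2$ on all later edges. These numbers do not depend on the outcomes of other gadgets. Moreover, the paths $P_i$ of different gadgets are edge-disjoint. Define
\[ A=\sum_{e\in P_s}\frac{c(e)}{m_e+1}-\sum_{e\in P_{\bar s}}\frac{c(e)}{m_e+1},\qquad D_i=\sum_{e\in P_i\text{ not first}}\frac{c(e)}{m_e(m_e+1)} . \]
Let $\beta_i\le D_i$ be one sixth of the cost of the second edge of $P_i$, or $0$ if there is none.

To \emph{switch} is to reverse the coin of $v$. This moves $t$ from $P_s$ to $P_{\bar s}$ and lowers $\sum_ec(e)H(n_e)$ by $A$. If $\E A^+>b$, we toss the coins, switch if $A>0$, and dissolve the gadget. This lowers $\Psi$ in expectation, and it leaves the value of $A$ in other gadgets unchanged. After doing so for all gadgets, we call the configuration \emph{settled}. Switching negates $A$, so in a settled configuration every gadget satisfies
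\begin{equation}\label{eq:settled}
\E A^-=\E A^+\le b .
\end{equation}

For a set $B$ of links of the gadget, define the \emph{excess}
\[ \exc(B)=\begin{cases}\big(A+D_s-D_{\bar s}+\beta_{\bar s}[f_{\bar s}\notin B]\big)^+&\text{if }f_s\in B\subseteq\{f_1,f_2\},\\[2pt] D_s\,\big[\,|B\cap\{t,f,f_s\}|\ge2\,\big]+D_{\bar s}\,\big[\,\{f,f_{\bar s}\}\subseteq B\,\big]&\text{otherwise.}\end{cases} \]

\begin{lemma}\label{lem:exc}
Fix all outcomes and delete any set of links. Switch in each gadget whose deleted links fall under the first case above and have positive excess. Then $\sum_ec(e)H(n_e)$ decreases by at least the total share of the deleted links plus the total excess of the gadgets.
\end{lemma}
\begin{proof}
Suppose $k$ of the links through $e$ are deleted. We bound from below the decrease of $H(n_e)$ minus $k/n_e$, where $n_e$ is the count before the deletion.

If $e$ is not affected by a switch, this quantity is nonnegative. If in addition $k\ge2$, it is at least $1/(n_e(n_e-1))$. Since $n_e\le m_e+1$ on $P_1\cup P_2$, this accounts for the second case.

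Now consider a switch, and write $m=m_e$. On the first edge of $P_s$, the quantity is $\frac1{m+1}$. On the other edges of $P_s$ we have $k\ge1$, and it is
\[ H(m+1)-H(m-k)-\tfrac k{m+1}\ge\tfrac1m=\tfrac1{m+1}+\tfrac1{m(m+1)} . \]
On $P_{\bar s}$ it is $H(m)-H(m+1-k)-\frac km$. This equals $-\frac1{m+1}$ if $k=0$, and is always at least $-\frac1m$. We have $k=0$ on the first edge of $P_{\bar s}$, and also on the second edge if $f_{\bar s}$ is not deleted. Summing over the edges gives the first case.
\end{proof}

For an outcome $K$, let $W_K$ be the tree formed by the links of the gadget. Let $\Delta_K$ be their shares, averaged over the outcomes of all other gadgets. For $L\subseteq N$ with $|L|\ge2$, put
\[ \varphi(L)=\E_K\max\{\Delta_K(B)+\exc(B):B\in\mathcal B_{W_K}(L)\}-b . \]
The next lemma says that the gadget can be treated as a fixed weighted tree, although its bonus is lost whenever it is touched.

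\begin{lemma}\label{lem:local}
For each gadget of a settled configuration, there is a spanning tree $W$ on $N$ with real weights $d$ such that $d(W)\ge\E\Delta_K(W_K)$ and $\drop_d(L)\le\varphi(L)$ for all $L\subseteq N$ with $|L|\ge2$.
\end{lemma}
\begin{proof}
Put $X=D_s-D_{\bar s}+\beta_{\bar s}-A^-\le D_s$ and $\rho=\frac58X^+$. If $w_s$ is a leaf, then $\rho=0$. By symmetry $\E D_s=\E D_{\bar s}$. Each bottom edge lies on $P_{\bar s}$ with probability $\frac14$, so $\E\beta_{\bar s}=\frac{180}{24}b$. With~\eqref{eq:settled} we get
\[ \E\rho\ge\tfrac58\big(\tfrac{15}2b-b\big)\ge4b . \]
Let $u(B)=\exc(B)-\rho\,[f_s\in B]$. The definitions give:
\begin{itemize}
\item $u(B)\ge0$ unless $B=\{f_1,f_2\}$;
\item $u(B)\ge\frac38D_s$ if $B$ contains two of $t,f,f_s$;
\item $u(\{f,f_{\bar s}\})=D_{\bar s}$;
\item $u(\{f_1,f_2\})\ge(X-\beta_{\bar s})^+-\frac58X^+\ge-\frac58\min\{D_s,\beta_{\bar s}\}$.
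\end{itemize}

\begin{claim}
For $|L|\ge2$ and any choice of sets $B_K\in\mathcal B_{W_K}(L)$, we have $\E\,u(B_K)\ge-(|L|-2)\,b$.
\end{claim}

Call $K$ \emph{bad} if $B_K=\{f_1,f_2\}$. We may assume that some outcome is bad. Then $|L|=3$, both $w_i$ are internal, and there are eight outcomes. Let $a_i$ and $a_i'$ be the tips of the two children of $w_i$. In a bad outcome, the one that is not $\tip(w_i)$ is isolated in $W_K-B_K$, and so lies in $L$. Up to symmetry, this leaves two possibilities.

Suppose $L=\{a_1,a_1',a_2\}$. Fix the coin of $w_1$, and with it $D_1$. Only the two outcomes with $\tip(w_2)=a_2'$ can be bad, and each has $u\ge-\frac58D_1$. In the two outcomes with $\tip(w_2)=a_2$, we must have $B_K=\{f,f_1\}$. This gives $u\ge\frac38D_1$ for $s=1$ and $u=D_1$ for $s=2$. The sum over these four outcomes is nonnegative.

Suppose $L=\{a_1,a_2,o\}$. Let $\beta_i'$ be the value of $\beta_i$ when $\tip(w_i)=a_i'$. Only the two outcomes with tips $a_1',a_2'$ can be bad, and their values of $u$ sum to at least $-\frac58(\beta_1'+\beta_2')$. In the outcome with tips $a_1',a_2$ and $s=1$, the subtree spanning $L$ consists of $t,f,f_1$. Hence $u\ge\frac38\beta_1'$ there, and the symmetric outcome has $u\ge\frac38\beta_2'$. Since $\beta_1'+\beta_2'\le30b$, the average over all eight outcomes is at least $-\frac{30}{32}b$. This proves the claim.

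\smallskip
Give each link $\lambda\in W_K$ the weight $\omega_K(\lambda)=\Delta_K(\lambda)-b+\rho\,[\lambda=f_s]$. For $B\in\mathcal B_{W_K}(L)$,
\[ \Delta_K(B)+\exc(B)-b=\omega_K(B)+u(B)+(|L|-2)\,b . \]
The claim therefore gives $\varphi(L)\ge\E\drop_{\omega_K}(L)$. By Lemma~\ref{lem:bridge}, the program~\eqref{lp} on $N$ with costs $\varphi$ has value at least
\[ \E\,\omega_K(W_K)\ge\E\Delta_K(W_K)-4b+\E\rho\ge\E\Delta_K(W_K). \]
Its dual maximizes $z(|N|-1)-\sum_Sy_S(|S|-1)$ over $z\in\mathbb R$ and $y\ge0$, subject to
\[ z(|L|-1)-\sum_Sy_S(|S\cap L|-1)^+\le\varphi(L)\qquad\text{for all }L\subseteq N,\ |L|\ge2 . \]
The function $S\mapsto(|S\cap L|-1)^+$ is intersecting supermodular. By standard uncrossing, some optimal $y$ thus has laminar support.

Let $W$ be a spanning tree on $N$ in which every set of this support induces a subtree. Put $d(e)=z-\sum_{S\supseteq e}y_S$. Then $d(W)$ is the dual optimum. Any $B\in\mathcal B_W(L)$ has at least $(|S\cap L|-1)^+$ edges inside each such $S$, so $d(B)\le\varphi(L)$.
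\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:gap}}

Start from a minimum spanning tree on $R$, taking each of its edges as a copy with one plain link. The initial potential is $\mst\le2\,\OPT\le3\cost(x)$, where the last inequality follows from the $\ln(4)$ bound of~\cite{GORZ}. Put $\|x\|=\sum_Qx_Q\le|R|$. One \emph{round} consists of the following steps.
\begin{enumerate}
\item Settle the configuration, and let $\Theta$ be its cost. Form a spanning tree $U$ on $R$ from the plain links, weighted by their expected shares, and from the weighted trees of Lemma~\ref{lem:local}. Its weights $d$ satisfy $d(U)\ge\Theta$.
\item Choose a component $Q$ with probability $x_Q/\|x\|$, and a set $B\in\mathcal B_U(Q)$ of maximum weight. Orient $U-B$ towards the terminals of $Q$. For each gadget, with terminal set $N$ and tree $W\subseteq U$, let $L$ be the set of terminals of $N$ with no outgoing edge in $W-B$. Then $B\cap W\in\mathcal B_W(L)$.
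\item Delete the plain links in $B$. In each gadget with $|L|\ge2$, toss the coins, delete a set of links attaining the maximum in $\varphi(L)$, switch as in Lemma~\ref{lem:exc}, and dissolve the gadget.
\item Add a freshly decorated copy of $Q$.
\end{enumerate}

We check that the result is a configuration. Fix any outcomes, and consider the links left in Step~3 before switching. They form a forest. Orient the links of each gadget towards its set $L$, and the plain links as in $U-B$. Every terminal then has the same out-degree as in $U-B$. So each connected component contains exactly one terminal of $Q$. A switch does not change these components, because $f$ is present. Step~4 therefore restores a spanning tree.

By Lemma~\ref{lem:exc}, Step~3 lowers $\Psi$ in expectation by at least the weight of the plain links in $B$ plus the sum of $\varphi(L)$ over the touched gadgets. By Lemma~\ref{lem:local}, this is at least $d(B)=\drop_d(Q)$. Lemmas~\ref{lem:bridge} and~\ref{lem:new} now show that Steps 2--4 increase $\Psi$ in expectation by at most
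\[ \frac1{\|x\|}\sum_Qx_Q\big(\alpha\,c(Q)-\drop_d(Q)\big)\le\frac{\alpha\cost(x)-\Theta}{\|x\|}. \]
Settling does not increase the expected potential, and $\Psi\ge0$ throughout. Hence, over $n=\lceil3|R|/\epsilon\rceil$ rounds, the average of $\E\,\Theta$ is at most
\[ \alpha\cost(x)+\|x\|\,\mst/n\le(\alpha+\epsilon)\cost(x). \]
Take the settled configuration of a uniformly random round, toss its remaining coins, and return a Steiner tree contained in the edges with $n_e\ge1$. Each round takes polynomial time, since Lemma~\ref{lem:local} only requires an LP of constant size. Letting $\epsilon\to0$ gives the bound on the integrality gap.\hfill$\square$

\end{document}
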